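\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=magenta,urlcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheoremstyle{principle}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}#1}
\theoremstyle{principle}
\newtheorem*{principle}{}

\newcommand{\RCA}{\mathsf{RCA}}
\newcommand{\WKL}{\mathsf{WKL}}
\newcommand{\RT}{\mathsf{RT}}
\newcommand{\SRT}{\mathsf{SRT}}
\newcommand{\COH}{\mathsf{COH}}
\newcommand{\BME}{\mathsf{BME}}
\newcommand{\BS}{\mathsf{B}\Sigma}
\newcommand{\IS}{\mathsf{I}\Sigma}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Hcal}{\mathcal{H}}
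\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\converges}{\mathord{\downarrow}}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The $\mathsf{SRT}^2_2$ vs.\ $\mathsf{COH}$ problem in all models of $\mathsf{B}\Sigma^0_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stable Ramsey's theorem for pairs ($\SRT^2_2$) was separated from the cohesiveness principle ($\COH$) by Chong, Slaman, and Yang over a specially constructed nonstandard model of arithmetic, and by Monin and Patey over the standard model. We separate the two principles over every countable first-order structure over which $\SRT^2_2$ can hold. More precisely, every countable topped model of $\RCA_0+\BS^0_2$ has an $\omega$-extension satisfying $\WKL_0+\SRT^2_2+\neg\COH$. This theory is therefore $\Pi^1_1$-conservative over $\RCA_0+\BS^0_2$, and no arithmetical hypothesis consistent with $\SRT^2_2$ makes it equivalent to Ramsey's theorem for pairs.
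\end{abstract}

\maketitle

\section{Introduction}

A large part of the reverse mathematics of combinatorics has grown out of the study of one statement, Ramsey's theorem for pairs and two colors ($\RT^2_2$). This study has a second-order side, which asks what sets the theorem produces, and a first-order side, which asks what it proves about numbers. The two sides interact, since an implication between set existence principles may hold or fail according to the first-order universe in which it is interpreted. We examine this interaction for the two principles into which Cholak, Jockusch, and Slaman~\cite{CJS} decomposed $\RT^2_2$. Background on reverse mathematics can be found in Simpson~\cite{Simpson} and Hirschfeldt~\cite{Hirschfeldt}, and on fragments of arithmetic in H\'ajek and Pudl\'ak~\cite{HP}.

\begin{definition}
\
\begin{enumerate}
\item A coloring $f:[\mathbb{N}]^2\to 2$ is \emph{stable} if $\lim_y f(x,y)$ exists for each $x$. A set is \emph{homogeneous} for $f$ if all its pairs get the same color.
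\item A set $C$ is \emph{cohesive} for a sequence of sets $\seq{R_0,R_1,\ldots}$ if, for each $j$, one of $C\cap R_j$ and $C\setminus R_j$ is bounded.
\end{enumerate}
\end{definition}

\begin{principle}[Stable Ramsey's theorem for pairs ($\SRT^2_2$)]
For each stable coloring $f:[\mathbb{N}]^2\to 2$, there is an infinite set homogeneous for $f$.
\end{principle}

\begin{principle}[Cohesiveness principle ($\COH$)]
For each sequence of sets, there is an infinite set cohesive for it.
\end{principle}

Over $\RCA_0$, the conjunction of these principles is equivalent to $\RT^2_2$, and $\SRT^2_2$ implies the bounding scheme $\BS^0_2$ (see~\cite{CJS,Mileti}). The question of whether $\SRT^2_2$ implies $\COH$ has been answered negatively twice. Chong, Slaman, and Yang~\cite{CSY} used a nonstandard model built for the purpose, in which stable colorings have low homogeneous sets. The standard cut of their model is $\Sigma_2$-definable, and the model satisfies a saturation property and a scheme $\BME$ of bounded monotone enumeration. The version for $\omega$-models became known as the $\SRT^2_2$ vs.\ $\COH$ problem. It was investigated by Cholak, Dzhafarov, Hirschfeldt, and Patey~\cite{CDHP}, among others, and settled by Monin and Patey~\cite{MP}.

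Both of these first-order universes are much stronger than $\SRT^2_2$ requires. Kreuzer and Yokoyama~\cite{KY} showed that $\BME$ amounts to the well-foundedness of each ordinal below $\varepsilon_0$, and so yields all the $\Pi_3$ theorems of Peano arithmetic. By contrast, after partial results including those of Patey and Yokoyama~\cite{PY} and Le Hou\'erou, Levy Patey, and Yokoyama~\cite{LPY}, Hwang~\cite{Hwang} has recently proved that $\RT^2_2$ is $\Pi^1_1$-conservative over $\RCA_0+\BS^0_2$. Thus $\SRT^2_2$ is compatible with every consistent first-order extension of $\BS_2$. About many such extensions, for instance those in which Ackermann's function is not total, the two known separations say nothing. This leaves the following general form of the problem.

\begin{principle}[The $\SRT^2_2$ vs.\ $\COH$ problem over $M$]
Given a countable model $M$ of $\BS_2$, does $\SRT^2_2$ imply $\COH$ in the models of $\RCA_0$ with first-order part $M$?
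\end{principle}

We answer this question for all $M$. Recall that a model $(M,S)$ is \emph{topped} if $S$ consists of the sets computable in one of its members. An \emph{$\omega$-extension} of $(M,S)$ is a structure $(M,S')$ with $S\subseteq S'$. Here $M$ need not be standard.

\begin{theorem}\label{T:main}
Every countable topped model $\Mcal$ of $\RCA_0+\BS^0_2$ has an $\omega$-extension satisfying $\WKL_0+\SRT^2_2+\neg\COH$. If $\Mcal$ satisfies $\IS^0_2$, then the extension can be chosen to satisfy it as well.
\end{theorem}

\begin{corollary}\label{C:main}
\
\begin{enumerate}
\item $\WKL_0+\SRT^2_2+\neg\COH$ is $\Pi^1_1$-conservative over $\RCA_0+\BS^0_2$. The same is true if $\IS^0_2$ is added to both theories.
\item A countable structure is the first-order part of a model of $\RCA_0+\SRT^2_2+\neg\COH$ if and only if it satisfies $\BS_2$.
\item If $\Gamma$ is a set of $\Sigma^1_1$ sentences and $\RCA_0+\Gamma+\SRT^2_2$ is consistent, then this theory proves neither $\COH$ nor $\RT^2_2$.
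\end{enumerate}
\end{corollary}

Theorem~\ref{T:main} contains the three results just discussed, and its proof uses none of them. For standard $M$ it is the theorem of Monin and Patey. For $M$ not satisfying $\IS_2$ it gives the non-implications of Chong, Slaman, and Yang, though not their low solutions. If we forget about $\neg\COH$, it gives Hwang's theorem for $\SRT^2_2$. The version for $\RT^2_2$ then follows from the conservativity of $\COH$~\cite{CSY2} by Yokoyama's amalgamation theorem~\cite{Yokoyama}.

The difficulty lies in the conflict between two goals. To preserve $\BS^0_2$, we must decide the jump of a homogeneous set in blocks of nonstandard size. To keep $\COH$ false, we must ensure that this jump is not of PA degree over the jump of the ground model. In the presence of $\IS^0_2$, a block can be decided at the price of one binary choice, and an argument of Liu~\cite{Liu} lets us make enough such choices. Without $\IS^0_2$, our method for deciding a block requires a choice among nonstandardly many options, and such choices could code a PA degree. We show that the options can be made highly redundant, in a partition regular way. We then use up this redundancy to make the outcomes of computations independent of the option chosen. We can afford to do so because, when $\IS^0_2$ fails, the construction has boundedly many steps.

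Section~\ref{S:prelim} collects the facts we need about jumps in nonstandard models. In Section~\ref{S:reflect}, we introduce reflecting sets, use them to control the jump, and prove the covering lemma that supplies the redundancy. Sections~\ref{S:ind} and~\ref{S:noind} show how to add one homogeneous set, with and without $\IS^0_2$ respectively. We assemble the extension in Section~\ref{S:extension}, and close in Section~\ref{S:questions} with some open problems.

\section{Cohesiveness and jumps in nonstandard models}\label{S:prelim}

Fix a countable model $M$ of $\IS_1$. By a \emph{set} we mean any subset of $M$. \emph{Finite} means coded in $M$, and \emph{infinite} means unbounded in $M$. When we mean true finiteness, we say \emph{standard}. A set is \emph{regular} if all its bounded initial segments are finite. Sequences are coded so that a proper extension has a larger code.

Formulas may have parameters from $M$. A set is \emph{$Z$-computable} if it is $\Delta_1(Z)$, and a function is \emph{partial $Z$-computable} if its graph is $\Sigma_1(Z)$. We write $\BS_n(Z)$ or $\IS_n(Z)$ to mean that $(M,Z)$ satisfies the indicated scheme, together with $\Delta_0(Z)$ induction. For regular $Z$, the $\Sigma_1(Z)$ relations are given in the usual way by Turing functionals with indices in $M$, and $Z'=\{e:\Phi^Z_e(e)\converges\}$. A computation with $s$ steps queries only numbers below $s$. For a finite set $E$, we write $\Phi_e^{Z\oplus E}(x)\converges$ only if the computation halts within $\max E$ steps. Convergence is then preserved under end-extensions of $E$.

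We use the following standard facts freely (see~\cite{HP} and~\cite[Section 2]{Patey}).
\begin{itemize}
\item Suppose $\BS_1(Z)$. Then the $\Sigma_1(Z)$ relations are closed under bounded quantification. The $Z$-computable sets are regular, and so obey induction and the least number principle. If $W$ is $Z$-computable, then every $\Sigma_1(W)$ relation is $\Sigma_1(Z)$. The parameter theorem and the recursion theorem hold relative to $Z$.
\item For regular $Z$, we have $\IS_1(Z)$ if and only if all $\Sigma_1(Z)$ sets are regular, if and only if $Z'$ is regular.
\item If $\BS_2(Y)$, then $\BS_1(Y')$, and the $\Sigma_2(Y)$ and $\Sigma_1(Y')$ relations coincide. In this case, $\IS_2(Y)$ is equivalent to $\IS_1(Y')$.
\item If $\BS_1(R)$, and both $Y$ and $Y'$ are $R$-computable, then every $\Sigma_2(Y)$ relation is $\Sigma_1(R)$. Hence $\BS_2(Y)$ holds, and $\IS_1(R)$ implies $\IS_2(Y)$.
\end{itemize}

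We also need three known results on paths through trees.

\begin{lemma}[H\'ajek~\cite{Hajek}]\label{L:lowbasis}
If $\BS_2(Y)$, then every infinite $Y$-computable binary tree has a path $G$ such that $G$ and $(Y\oplus G)'$ are $Y'$-computable.
\end{lemma}

For a set $Q$, let $Q_z=\{x:\seq{z,x}\in Q\}$ be its $z$th \emph{column}, and let $Q^{<b}=\bigoplus_{z<b}Q_z$. The next lemma is obtained by applying the previous one to the usual tree whose paths code Scott sets.

\begin{lemma}[{see~\cite[Section 2]{Patey}}]\label{L:scott}
If $\BS_2(Y)$, then there is a set $Q$ such that $Q_0=Y$, both $Q$ and $Q'$ are $Y'$-computable, and for each $b$, every infinite $Q^{<b}$-computable binary tree has a path among the columns of $Q$. In particular, every $Q^{<b}$-computable set is a column of $Q$.
\end{lemma}

\begin{lemma}[Simpson and Smith~\cite{SS}]\label{L:SS}
Suppose $\BS_1(P)$. Every infinite, $P$-computable, $P$-computably bounded tree has a path $K$ such that $\BS_1(P\oplus K)$.
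\end{lemma}

Without $\Sigma_1$ induction, a recursion need not continue through all of $M$. As in~\cite{CSY,LPY}, it is enough that it produce unboundedly large values.

\begin{lemma}\label{L:runs}
Suppose $\BS_1(R)$, and let $\theta(r,y)$ be an $R$-computable relation. Call a finite sequence $r$ a \emph{run} if, for each $n<|r|$, the number $r(n)$ is the least $y$ with $\theta(r\res n,y)$. Suppose that for every run $r$ there is a $y$ with $\theta(r,y)$. Then the runs form an infinite $R$-computable set that is linearly ordered by extension. Their lengths form an initial segment of $M$ closed under successor.
\end{lemma}

\begin{proof}
Being a run is defined by bounded quantification over $\theta$. Two runs cannot have a first point of disagreement, so they are comparable. By the least number principle, each run can be extended by one term. If the set of runs were bounded, it would be finite and have a member of greatest code, which is impossible.
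\end{proof}

For the rest of the paper, fix a set $X$ with $\BS_2(X)$. It will be the top of the ground model. We read outputs of computations as binary strings when convenient. Define a partial $X'$-computable function $J$ by letting $J(j)$ be the $j$th bit of the string $\Phi_j^{X'}(0)$, if this string is defined and has length greater than $j$. A binary string or $\{0,1\}$-valued total function $\xi$ is \emph{DNC} if $\xi(j)\neq J(j)$ whenever both sides are defined. The following is the easy direction of the characterization of cohesive degrees by Jockusch and Stephan~\cite{JS}; see Belanger~\cite{Belanger} for its formalization.

\begin{lemma}\label{L:coh}
No DNC function is $X'$-computable. There is an $X$-computable sequence $\vec R$ such that, if $\BS_2(Y)$ and $Y$ computes both $X$ and an infinite set cohesive for $\vec R$, then $Y'$ computes a DNC function.
\end{lemma}

\begin{proof}
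If $h$ is an $X'$-computable $\{0,1\}$-valued function, the recursion theorem gives an $e$ with $\Phi^{X'}_e(0)=h\res(e+1)$. Then $J(e)=h(e)$.

Write $J(j)=v$ as $(\exists y)\,\theta(j,v,y)$, with $\theta$ a $\Pi_1(X)$ formula. Let $J_x(j)$ be the first coordinate of the least pair $\seq{v,y}<x$, with $v<2$, for which $\theta(j,v,y)$ is not refuted in $x$ steps. If there is no such pair, let $J_x(j)=0$. By $\IS_1(X)$, we have $\lim_xJ_x(j)=J(j)$ whenever $J(j)$ is defined. Put $R_j=\{x:J_x(j)=1\}$. If $C$ is infinite and cohesive for $\vec R$, then $h(j)=1-\lim_{x\in C}J_x(j)$ is a total DNC function whose graph is $\Sigma_2(X\oplus C)$.
\end{proof}

\section{Reflecting sets and jump control}\label{S:reflect}

In this section and the next two, $Y$ is a set that computes $X$ and satisfies $\BS_2(Y)$. We put $P=Y'$, and fix a $P$-computable partition $M=A_0\sqcup A_1$. We also fix $Q$ as in Lemma~\ref{L:scott}. Thus $\IS_1(Q)$ holds, and all $\Sigma_1(Q)$ and $\Pi_1(Q)$ relations are $P$-computable. Our aim is to find an infinite subset of $A_0$ or $A_1$ with a weak jump.

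The oracle $P$ can answer $\Sigma_1$ questions about the columns of $Q$, but not about the sets $A_i$. We therefore look for columns about which the answers are realized inside $A_i$. For $e=\seq{n,j}$ and a finite set $D$, let $\varphi_e(D)$ be the statement $\Phi_n^{Q^{<j}}(D)\converges$. For $e<b$, these statements involve only $Q^{<b}$.

\begin{definition}
\
\begin{enumerate}
\item A set $Z$ is \emph{$b$-reflecting for $A_i$} if, for each $e<b$ such that $\varphi_e$ holds of some finite subset of $Z$, it also holds of some finite subset of $Z\cap A_i$.
\item A \emph{$b$-pair} is a pair $(z_0,z_1)$ such that $Q_{z_i}$ is $b$-reflecting for $A_i$, for both $i<2$.
\item A pair $(z_0,z_1)$ \emph{covers} $x$ if $x\in Q_{z_0}\cup Q_{z_1}$.
\item A finite set of pairs is \emph{$k$-large} if, for every set of at most $k$ numbers, a single one of its pairs covers all these numbers.
\end{enumerate}
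\end{definition}

\noindent By $\BS_1(P)$, being a $b$-pair is a $\Sigma_1(P)$ property, uniformly in $b$. Being $k$-large is $\Pi_1(Q)$, and hence $P$-computable.

We first show that enough mutually compatible reflecting sets give a solution. The construction is a form of the first jump control of~\cite{CJS}, with requirements taken in blocks as in~\cite{CSY,LPY}. For finite $F$, let $Q_F=\bigcap_{z\in F}Q_z$, with $Q_\emptyset=M$.

\begin{proposition}\label{P:control}
Suppose that $R$ computes $P$ and that $\BS_1(R)$. Let $i<2$, and let $\Fcal$ be a $\Sigma_1(R)$ set such that
\begin{enumerate}
\item[(a)] $Q_F$ is infinite for every finite $F\subseteq\Fcal$;
\item[(b)] for every $b$, there is a $z\in\Fcal$ such that $Q_z$ is $b$-reflecting for $A_i$.
\end{enumerate}
Then there is an infinite $G\subseteq A_i$ such that $G$ and $(Y\oplus G)'$ are $R$-computable.
\end{proposition}

\begin{proof}
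For finite $E$, let $u_c(E)$ be the number of $e<c$ with $\Phi_e^{Y\oplus E}(e)\converges$, increased by one if $E$ has an element greater than $c$. This quantity does not decrease under end-extension. We claim that for all $c$, all finite $E$, and all finite $F\subseteq\Fcal$, there are a $z\in\Fcal$ and an end-extension $E^+$ of $E$ such that
\begin{enumerate}
\item[(i)] $E^+\setminus E\subseteq Q_F\cap A_i$;
\item[(ii)] $u_c(E^+\cup D)=u_c(E^+)$ for every finite $D\subseteq Q_{F\cup\{z\}}$ lying above $E^+$.
\end{enumerate}
For each $r\leq c+1$, the statement
\[
\text{$D\subseteq Q_F$, \ $D$ lies above $E$, \ and \ $u_c(E\cup D)\geq r$}
\]
is equivalent to $\varphi_{e_r}(D)$, for an index $e_r$ given by the parameter theorem. Choose $b$ above all the $e_r$, and choose $z$ by (b). By $\IS_1(Q)$, there is a greatest $r$ such that $\varphi_{e_r}$ holds of a finite subset of $Q_z$. By reflection, it holds of some $D_0\subseteq Q_z\cap A_i$. Then $E^+=E\cup D_0$ satisfies (i), and it satisfies (ii) by the maximality of $r$. This proves the claim.

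Conditions (i) and (ii) are $P$-computable. So we may apply Lemma~\ref{L:runs} to the following recursion. Start with $E_0=F_0=\emptyset$. At step $n$, let $c_n$ be the code of the run recording the earlier steps. Find $E_{n+1}$ and $z_n$ as in the claim for $c_n$, $E_n$, and $F_n$, together with a witness that $z_n\in\Fcal$. Put $F_{n+1}=F_n\cup\{z_n\}$. The numbers $c_n$ are unbounded. Let $G=\bigcup_nE_n\subseteq A_i$.

By (a) and (ii), the set $E_{n+1}$ has an element greater than $c_n$. Hence $G$ is infinite and $R$-computable. For $m>n$, we have $E_m\setminus E_{n+1}\subseteq Q_{F_{n+1}}$, so that $u_{c_n}(E_m)=u_{c_n}(E_{n+1})$. It follows that for $e<c_n$, we have $e\in(Y\oplus G)'$ if and only if $\Phi_e^{Y\oplus E_{n+1}}(e)\converges$. Thus $(Y\oplus G)'$ is $R$-computable.
\end{proof}

We now turn to the existence of reflecting sets. With $\Sigma_2$ induction, one pair is enough.

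\begin{lemma}\label{L:onepair}
If $\IS_2(Y)$, then for every $b$ there is a $b$-pair that covers all numbers.
\end{lemma}

\begin{proof}
Let $C_i$ be the set of $e<b$ such that $\varphi_e$ holds of a finite subset of $A_i$. By $\IS_1(P)$, both $C_i$ are finite, and there is a $t$ such that witnesses for their elements can be found inside $[0,t)$. Let $A$ be the function with value $i$ on $A_i$. Consider the binary strings $\rho$ comparable with $A\res t$ such that, for each $i<2$ and each $e<b$ outside $C_i$, no $D\subseteq\rho^{-1}(i)$ is seen to satisfy $\varphi_e$ within $|\rho|$ steps. They form a $Q^{<b}$-computable tree, which is infinite because it contains every initial segment of $A$. Take a path $Z$ among the columns of $Q$. Each $Z^{-1}(i)$ is a column. If $e<b$ and $\varphi_e$ holds of a finite subset of $Z^{-1}(i)$, then $e\in C_i$, so $\varphi_e$ holds of a subset of $A_i\cap[0,t)\subseteq Z^{-1}(i)$.
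\end{proof}

Without $\Sigma_2$ induction, the sets $C_i$ need not be finite. The substitute is the following covering lemma. Its case $k=1$ is all that is needed for conservativity alone, and we claim no priority for that case. (We know Hwang's theorem from the account in~\cite{Patey}, and have not compared the proofs.) The failure of $\COH$ will depend on taking $k$ very large.

\begin{lemma}\label{L:cover}
For all $b$ and all $k\geq1$, there is a $k$-large finite set of $b$-pairs.
\end{lemma}

\begin{proof}
A \emph{box} is a $k$-tuple $B=(B_0,\ldots,B_{k-1})$ of sets. It \emph{contains} the $k$-tuples of numbers in $B_0\times\cdots\times B_{k-1}$. For $S\subseteq k$, put $B_S=\bigcup_{j\in S}B_j$. Let $V_N(B)$ be the number of pairs $(S,e)$, with $S\subseteq k$ and $e<b$, such that some $D\subseteq B_S\cap[0,N)$ is seen to satisfy $\varphi_e$ within $N$ steps. Then $V_N(B)\leq b2^k$, and $V_N(B)$ does not decrease if we enlarge $N$ or the sets $B_j$.

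Call a finite list of numbers $v_0,\ldots,v_{r-1}$ \emph{feasible} if, for every $N$, there are boxes $B^0,\ldots,B^{r-1}$ of subsets of $[0,N)$ that together contain all of $[0,N)^k$ and satisfy $V_N(B^s)\leq v_s$ for each $s<r$. The \emph{weight} of the list is
\[
\sum_{s<r}(2^k+1)^{v_s}.
\]
The list with the single entry $b2^k$ is feasible. There are finitely many lists of weight at most $w$, so the existence of a feasible one is a $\Pi_1(Q)$ property of $w$. By $\IS_1(Q)$, we can fix a feasible list of least weight.

The witnesses to its feasibility are closed under restriction. They form an infinite $Q^{<b}$-computable tree, with a fixed finite bound on its branching. So a single column of $Q$ codes boxes $B^0,\ldots,B^{r-1}$ that together contain all of $M^k$ and satisfy $V_N(B^s)\leq v_s$ for all $N$ and $s$. Each of the sets $B^s_S$ is a column.

Fix $s$ and write $B=B^s$. We claim that there is a $\chi:k\to2$ such that $B_{\chi^{-1}(i)}$ is $b$-reflecting for $A_i$, for both $i<2$. Suppose not. For each $\chi$, define a box $B^\chi$ by
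\[
B^\chi_j=B_j\cap A_{\chi(j)}.
\]
The $2^k$ boxes $B^\chi$ together contain every tuple in $B$. Given $\chi$, there are $i<2$ and $e<b$ such that, for $S=\chi^{-1}(i)$, the statement $\varphi_e$ holds of a finite subset of $B_S$ but of no finite subset of $B_S\cap A_i=B^\chi_S$. Hence $V_N(B^\chi)<V_N(B)\leq v_s$ for all large $N$. By monotonicity, $V_N(B^\chi)\leq v_s-1$ for all $N$.

Since $A_0$ and $A_1$ are regular, the restrictions of these boxes to any $[0,N)$ form a finite object. So the list obtained by replacing $v_s$ with $2^k$ copies of $v_s-1$ is feasible. It has smaller weight, which is a contradiction. This proves the claim.

Thus, for each $s<r$, there is a $b$-pair that covers every element of $\bigcup_{j<k}B^s_j$. This property of $s$ and the pair is $\Sigma_1(P)$. By $\BS_1(P)$, there is a finite set of $b$-pairs containing such a pair for each $s$. Every $k$-tuple lies in one of the boxes, so this set is $k$-large.
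\end{proof}

The usefulness of largeness comes from the following observation.

\begin{lemma}\label{L:split}
If a $wk$-large set is divided into $w$ classes by a finite coloring, then one of the classes is $k$-large.
\end{lemma}

\begin{proof}
Otherwise, by $\BS_1(Q)$, we can choose for each class a set of at most $k$ numbers that no single pair in that class covers. The union of these sets has at most $wk$ elements, and no pair in the original set covers it.
\end{proof}

\section{Models with $\Sigma^0_2$ induction}\label{S:ind}

Our goal in this section is the following one-step theorem.

\begin{theorem}\label{T:ind}
Suppose that $\IS_2(Y)$ and that $Y'$ computes no DNC function. Then there are an $i<2$ and an infinite $G\subseteq A_i$ such that $\IS_2(Y\oplus G)$ and $(Y\oplus G)'$ computes no DNC function.
\end{theorem}

By Lemma~\ref{L:onepair}, we have a partition for each $b$, and must choose compatible halves from infinitely many of them. This is an instance of Flood's Ramsey-type K\"onig's lemma~\cite{Flood} relative to $Y'$, a problem first related to cohesiveness in~\cite[Section 2]{CDHP}. Say that a finite set $D$ is \emph{$i$-homogeneous} for a binary tree $T$ if, for every $N$, some $\pi\in T$ of length $N$ has value $i$ on all of $D\cap[0,N)$. The next proposition is Liu's theorem~\cite{Liu} for this problem, with the additional conclusion that induction is preserved.

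\begin{proposition}\label{P:liu}
Suppose that $\IS_1(P)$ and that $P$ computes no DNC function. For every infinite $P$-computable binary tree $T$, there are an $i<2$ and an infinite set $K$ such that all finite subsets of $K$ are $i$-homogeneous for $T$, we have $\IS_1(P\oplus K)$, and $P\oplus K$ computes no DNC function.
\end{proposition}

We follow Liu's method, taking care that his combinatorial lemma is applied only to standard numbers. A \emph{valuation} is a finite partial function $p$ with values in $\{0,1\}$. It is \emph{correct} if $J(j)\converges=p(j)$ for all $j\in\dom p$. Correctness is a $\Sigma_1(P)$ property.

\begin{lemma}[after Liu~\cite{Liu}]\label{L:valuations}
Suppose that $P$ computes no DNC function, and let $W$ be a $\Sigma_1(P)$ set of valuations with no correct member. For every standard $n$, there is a set $F$ of size $n$ such that no valuation with domain $F$ belongs to $W$.
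\end{lemma}

\begin{proof}
Let $W^*\supseteq W$ be the set of all $p$ such that $p\cup q\in W$ for some correct $q$ whose domain is disjoint from that of $p$. Then $W^*$ is $\Sigma_1(P)$ and omits the empty valuation. We prove the lemma for $W^*$, by external induction on $n$.

Suppose that $F$ works for $n$, but that for each $j\notin F$ there is a $p\in W^*$ with domain $F\cup\{j\}$. Let $h(j)=p(j)$ for the first such $p$ found. If $J(j)=p(j)$, then $p\res F\in W^*$, contrary to the choice of $F$. So $h(j)\neq J(j)$ whenever $j\notin F$ and $J(j)$ is defined. Choosing suitable values on the standard-size set $F$ makes $h$ a $P$-computable DNC function, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:liu}]
We build $K$ by an external sequence of conditions.

\runin{Conditions.}
A \emph{condition} consists of a number $t$, a set of \emph{branches} of standard size, and, for each branch $\beta$,
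\begin{itemize}
\item a finite set $F_\beta\subseteq[0,t)$;
\item a $\Pi_1(P)$ family $\Hcal_\beta$ of finite subsets of $[t,\infty)$, closed under subsets.
\end{itemize}
We require the \emph{covering property}: for every $N\geq t$, the interval $[t,N)$ is the union of sets $D_\beta\in\Hcal_\beta$, one for each branch. By $\BS_1(P)$, this is a $\Pi_1(P)$ statement. Put $[\beta]=\{F_\beta\cup D:D\in\Hcal_\beta\}$. A condition with number $t'\geq t$ \emph{extends} the given one if each of its branches $\beta'$ is assigned a \emph{parent} $\beta$ such that $F_{\beta'}\cap[0,t)=F_\beta$ and $[\beta']\subseteq[\beta]$.

The initial condition has $t=0$ and two branches $i<2$. For each, $F_i=\emptyset$, and $\Hcal_i$ consists of the $i$-homogeneous finite sets. It has the covering property since, by $\BS_1(P)$, each level of $T$ contains a node with extensions of all lengths.

\runin{Avoiding or meeting.}
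Let $c$ be a condition, and let $O$ assign to each branch $\beta$ a $\Sigma_1(P)$ family $O_\beta$ of finite sets. Let $c\setminus O$ be obtained from $c$ by replacing each $\Hcal_\beta$ with
\[
\{D\in\Hcal_\beta: F_\beta\cup D'\notin O_\beta\text{ for all }D'\subseteq D\}.
\]
If $c\setminus O$ has the covering property, it is an extension of $c$. We claim:
\begin{itemize}
\item[($*$)] If $c\setminus O$ is not a condition, then $c$ has an extension with the same branches, each its own parent, in which $F_\beta\in O_\beta$ for some $\beta$.
\end{itemize}
To see this, let $N$ witness the failure of the covering property. By $\BS_1(P)$, there is a covering of $[t,N)$ by sets $D_\gamma\in\Hcal_\gamma$ that can be continued to such a covering of $[t,N')$ for every $N'\geq N$. For some $\beta$ and $D'\subseteq D_\beta$, we have $F_\beta\cup D'\in O_\beta$. Replace $t$ by $N$, replace $F_\beta$ by $F_\beta\cup D'$, and replace each $\Hcal_\gamma$ by $\{D\subseteq[N,\infty):D_\gamma\cup D\in\Hcal_\gamma\}$. This gives the required extension.

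\runin{Deciding a block of the jump.}
Fix $b$. Let $u(F)$ be the number of $e<b$ with $\Phi_e^{P\oplus F}(e)\converges$, increased by one if $F$ has an element greater than $b$. We show that every condition $c$ has an extension in which $u$ is constant on each $[\beta]$. This property of a branch persists under extensions, so it suffices to obtain it for one given $\beta$ without adding branches.

Let $O^r_\beta=\{F:u(F)>r\}$, and let $O^r$ be empty at the other branches. By $\IS_1(P)$, there is a least $r\leq b+1$ such that $c_1=c\setminus O^r$ is a condition. In $c_1$, we have $u\leq r$ on $[\beta]$. If $r=0$, we are done. Otherwise $c_1\setminus O^{r-1}=c\setminus O^{r-1}$ is not a condition. By ($*$), we can extend $c_1$ so that $u(F_\beta)\geq r$. Then $u$ has the constant value $r$ on $[\beta]$.

\runin{Avoiding DNC functions.}
Fix $e$. Say that $\beta$ is \emph{finished} if, for some $j$, one of the following holds:
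\begin{itemize}
\item $\Phi_e^{P\oplus F_\beta}(j)\converges=J(j)\converges$;
\item there is no $F\in[\beta]$ with $\Phi_e^{P\oplus F}(j)\converges\in\{0,1\}$.
\end{itemize}
This property also persists under extensions. We show that every condition $c$ has an extension in which all branches are finished, by external induction on the number of unfinished branches. For a valuation $p$ and an unfinished $\beta$, let
\[
O^p_\beta=\{F:(\exists j\in\dom p)\ \Phi_e^{P\oplus F}(j)\converges=p(j)\}.
\]
For finished $\beta$, let $O^p_\beta$ be empty. The set $W$ of all $p$ such that $c\setminus O^p$ is not a condition is $\Sigma_1(P)$.

If $W$ has a correct member, then ($*$) finishes one more branch without adding any, and the inductive hypothesis applies. Otherwise, let $k$ be the number of branches. By Lemma~\ref{L:valuations}, there are distinct valuations $p_0,\ldots,p_k\notin W$ with a common domain. Write $\Hcal^s_\beta$ for the families of $c\setminus O^{p_s}$. Form a condition with the same $t$ and with branches $(\beta,s,s')$ for $s<s'\leq k$. This branch has parent $\beta$, finite set $F_\beta$, and family $\Hcal^s_\beta\cap\Hcal^{s'}_\beta$.

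To check the covering property, take for each $s\leq k$ a covering of $[t,N)$ by sets $D^s_\beta\in\Hcal^s_\beta$. By the pigeonhole principle, each element of $[t,N)$ lies in some $D^s_\beta\cap D^{s'}_\beta$ with $s<s'$. Every new branch is finished. Indeed, if $\beta$ was unfinished and $p_s(j)\neq p_{s'}(j)$, then both values $0$ and $1$ are excluded at $j$ on the branch $(\beta,s,s')$.

\runin{Verification.}
Since $M$ is countable, there is an $\omega$-sequence of successive extensions of the initial condition that carries out the last two steps for all $b$ and $e$. Call a branch \emph{alive} if its family contains $\{x\}$ for unboundedly many $x$. By the covering property, every condition has a branch that is alive, and the parent of such a branch is alive. By K\"onig's lemma, applied externally, there is a sequence $\beta_0,\beta_1,\ldots$ of such branches, each the parent of the next. Let $K=\bigcup_sF_{\beta_s}$ and $i=\beta_0$. Each $F_{\beta_s}$ is an initial segment of $K$, and $F_{\beta_{s'}}\in[\beta_s]$ for $s'\geq s$.

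Consider a stage $s$ at which the block $b$ has been decided. Since $\beta_s$ is alive, $F_{\beta_s}$ has an element greater than $b$. So $K$ is infinite and regular, and its finite subsets lie in $\Hcal_i$. Moreover,
\[
(P\oplus K)'\cap[0,b)=\{e<b:\Phi_e^{P\oplus F_{\beta_s}}(e)\converges\}
\]
is finite. Hence $\IS_1(P\oplus K)$ holds. Finally, for each $e$, some $\beta_s$ is finished for $e$, so $\Phi_e^{P\oplus K}$ is not a DNC function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ind}]
By Lemma~\ref{L:onepair}, a $P$-computable search assigns to each $b$ a $b$-pair $(z_{b,0},z_{b,1})$ that covers all numbers. Let $T$ consist of the binary strings $\pi$ such that $\bigcap_{b<|\pi|}Q_{z_{b,\pi(b)}}$ has an element $x\geq|\pi|$. This is an infinite $P$-computable tree. Take $i$ and $K$ from Proposition~\ref{P:liu}, and let $R=P\oplus K$ and $\Fcal=\{z_{b,i}:b\in K\}$.

Any finite subset of $\Fcal$ comes from a finite subset of $K$, which is $i$-homogeneous for $T$. This gives hypothesis (a) of Proposition~\ref{P:control}. Hypothesis (b) holds because $K$ is infinite. We obtain an infinite $G\subseteq A_i$ such that $G$ and $(Y\oplus G)'$ are $R$-computable. Since $\IS_1(R)$ holds and $R$ computes no DNC function, $G$ is as required.
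\end{proof}

\section{Models without $\Sigma^0_2$ induction}\label{S:noind}

When $\IS_2(Y)$ fails, we have only Lemma~\ref{L:cover}. We must now choose a pair from each of a sequence of large sets, as well as a half of each pair. The halves will cause no trouble, since there will be boundedly many of them, and a single number can code the right choices. The pairs will be chosen by a construction inside $M$, which treats each functional on only one input. For this reason we need to preserve a quantitative form of the property of computing no DNC function.

\begin{definition}
\
\begin{enumerate}
\item Let $\psi$ be a partial function from $M$ to binary strings. A \emph{bound} for $\psi$ is a total function $g$ such that $\psi(e)$ is never a DNC string of length at least $g(e)$.
\item A set $R$ with $\BS_1(R)$ is \emph{tame} if every partial $R$-computable function has an $R$-computable bound.
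\end{enumerate}
\end{definition}

\noindent By the parameter theorem, from a bound for $e\mapsto\Phi^R_e(0)$ we can compute a bound for any given partial $R$-computable function.

\begin{lemma}\label{L:tame}
The set $X'$ is tame. No tame set computes a DNC function.
\end{lemma}

\begin{proof}
By the definition of $J$, the function $e\mapsto e+1$ is a bound for $e\mapsto\Phi^{X'}_e(0)$. Now suppose that $g$ is an $R$-computable bound for $e\mapsto\Phi^R_e(0)$, and that $h$ is an $R$-computable DNC function. By the recursion theorem, $\Phi^R_e(0)=h\res g(e)$ for some $e$. This contradicts the choice of $g$.
\end{proof}

\begin{theorem}\label{T:noind}
Suppose that $\IS_2(Y)$ fails and that $Y'$ is tame. Then there are an $i<2$ and an infinite $G\subseteq A_i$ such that $\BS_2(Y\oplus G)$ and $(Y\oplus G)'$ is tame.
\end{theorem}

The proof thins out a tree of options until the computations with small indices no longer depend on the later options. The thinning is of the kind used in forcing with bushy trees (see Khan and Miller~\cite{KM}), with largeness in place of cardinality. A given level of the tree is thinned again at every later step. As the number of steps is bounded in advance, we can make each level large enough to survive them all.

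\begin{proof}
Let $g$ be a $P$-computable bound for $d\mapsto\Phi^P_d(0)$. Since $\IS_1(P)$ fails, there are a $\Sigma_1(P)$ formula $\eta$ and a number $a$ such that $\eta(0)$ holds, $\eta(n)$ implies $\eta(n+1)$ for all $n$, and $\eta(a)$ fails. By the parameter theorem, fix a computable function $d$ such that $\Phi^P_{d(u,m,e,\sigma)}(0)$ and $\Phi^P_u(m,e,\sigma)$ are either equal or both undefined. The construction depends on a number $u$, to be chosen later.

\runin{Parameters.}
We carry out a recursion as in Lemma~\ref{L:runs}, with oracle $P$. Step $n$ produces a finite set $\Omega_n$ of pairs and a finite tree $U_{n+1}$. A \emph{node of length $n$} is an element of $\Omega_0\times\cdots\times\Omega_{n-1}$. The tree $U_0$ consists of the empty node.

Suppose that the steps before $n$ have been completed, and let $b_n$ be the code of the run that records them. Put
\begin{align*}
\ell_n&=\max\{g(d(u,n,e,\sigma)):e\leq b_n\text{ and }\sigma\text{ is a node of length }n\},\\
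w_n&=\prod_{m\leq n}(2^{\ell_m}+1)^{b_m+1}.
\end{align*}
These numbers do not depend on $\Omega_n$.

\runin{Types.}
We regard a node $\tau$ of length $n+1$ as the function on $[0,b_n]$ that has value $\tau(l)$ at $b_l$, for $l\leq n$, and value $0$ elsewhere. The graph of this function answers all the queries of a computation with at most $b_n$ steps. For $m\leq n$, the \emph{$m$-type} of $\tau$ is the following list, indexed by $e\leq b_m$. If $\Phi_e^{P\oplus\tau}(0)$ halts within $b_n$ steps and outputs a string $\xi$ of length at least $\ell_m$, then the $e$th entry is $\xi\res\ell_m$. Otherwise, it is the symbol $\bot$. For each $l\leq n$, there are at most $w_l$ possibilities for the sequence of $m$-types with $m\leq l$.

\runin{Construction.}
At step $n$, we search for a witness to $\eta(n)$, for a $w_n^a$-large set $\Omega_n$ together with a witness that its members are $b_n$-pairs, and for a tree $U_{n+1}$. This tree must be a nonempty set of nodes of length at most $n+1$, closed under initial segments. We call its nodes of length $n+1$ \emph{leaves}, and require the following.
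\begin{enumerate}
\item[(T1)] Every node of $U_{n+1}$ of length at most $n$ belongs to $U_n$.
\item[(T2)] If $\sigma\in U_{n+1}$ has length $l\leq n$, then $\{\alpha\in\Omega_l:\sigma\alpha\in U_{n+1}\}$ is $w_l^{a-n-1}$-large.
\item[(T3)] For each $m\leq n$, leaves of $U_{n+1}$ that have the same initial segment of length $m$ have the same $m$-type.
\end{enumerate}
All these requirements are $P$-computable.

We check that the search succeeds. The earlier steps witness $\eta(n')$ for all $n'<n$. So $\eta(n)$ holds too, and $n<a$. The set $\Omega_n$ exists by Lemma~\ref{L:cover}. To find $U_{n+1}$, first extend each leaf of $U_n$ by all members of $\Omega_n$. In the resulting tree, every node of length $l\leq n$ has a $w_l^{a-n}$-large set of immediate successors.

Now prune this tree for $l=n,n-1,\ldots,0$ in turn. Let $\sigma$ have length $l$. The pruning done so far ensures that, for each immediate successor of $\sigma$, all remaining leaves extending that successor have the same $m$-types for $m\leq l$. (This is trivial when $l=n$.) These types divide the successors into at most $w_l$ classes. By Lemma~\ref{L:split}, one class is $w_l^{a-n-1}$-large. Keep the least such class, and delete the other successors with all their extensions. Then all remaining leaves extending $\sigma$ have the same $m$-types for $m\leq l$. This is a $P$-computable recursion on subsets of a fixed finite tree, so it can be completed using $\BS_1(P)$. The result satisfies (T1)--(T3).

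Let $I$ be the set of lengths of runs. By Lemma~\ref{L:runs}, it is an initial segment of $[0,a)$ closed under successor, and $\{b_n:n\in I\}$ is infinite and $P$-computable.

\runin{Choosing $u$.}
Define a partial $P$-computable function $\Psi_u(m,e,\sigma)$, for $m\in I$, $e\leq b_m$, and nodes $\sigma$ of length $m$, as follows. Search for the first $n\geq m$ such that some leaf of $U_{n+1}$ extends $\sigma$ and has an $m$-type whose $e$th entry is not $\bot$. Output that entry. By (T3), it does not matter which leaf is used. The construction succeeds for every $u$ and is uniform in $u$. By the recursion theorem, we can fix $u$ so that $\Phi^P_u=\Psi_u$.

\runin{Choosing the pairs.}
Say that a node \emph{covers} $x$ if all its entries do. By (T2), the successor sets in $U_n$ are $1$-large. Hence, by induction along a branch of the finite tree $U_n$, every $x$ is covered by some leaf of $U_n$.

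Consider the finite sequences $s$ with the following properties. First, $s$ has value $0$ outside $\{b_n:n\in I\}$. Second, $\seq{s(b_l):b_l<|s|}$ is a leaf of some $U_n$ and covers some $x\geq|s|$. By (T1), these sequences form a tree. It is $P$-computable and $P$-computably bounded, and by the previous paragraph it is infinite. By Lemma~\ref{L:SS}, it has a path $K$ with $\BS_1(P\oplus K)$. For $n\in I$, put $\sigma_n=\seq{K(b_l):l<n}$. Then $\sigma_n$ is a leaf of $U_n$, and covers infinitely many numbers.

\runin{Verification of tameness.}
We claim that $e\mapsto\Phi_e^{P\oplus K}(0)$ has a $P$-computable bound. Given $e$, let $m\in I$ be least with $e\leq b_m$, and put $g^+(e)=\ell_m$. This function is total and $P$-computable.

Suppose that $\Phi_e^{P\oplus K}(0)$ is a string $\xi$ of length at least $\ell_m$. For each $n\geq m$ in $I$, the node $\sigma_{n+1}$ is a leaf of $U_{n+1}$ extending $\sigma_m$. The $e$th entry of its $m$-type is either $\bot$ or $\xi\res\ell_m$. As the $b_n$ are unbounded, it is $\xi\res\ell_m$ for some $n$. By (T3),
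\[
\Phi^P_{d(u,m,e,\sigma_m)}(0)=\Psi_u(m,e,\sigma_m)=\xi\res\ell_m.
\]
Since $\ell_m\geq g(d(u,m,e,\sigma_m))$, the string $\xi\res\ell_m$ is not DNC. Hence neither is $\xi$, which proves the claim. It follows that every partial $(P\oplus K)$-computable function has a $P$-computable bound.

\runin{Choosing the halves.}
Write $K(b_l)=(z_{l,0},z_{l,1})$. We claim that there is a binary string $\pi$ of length $a$ such that
\[
Z(\pi,n)=\bigcap_{l<n}Q_{z_{l,\pi(l)}}
\]
is infinite for all $n\in I$. Suppose not. Then for each $\pi$ there are an $N$ and an $n\in I$ such that $b_n<N$ and $Z(\pi,n)\subseteq[0,N)$. This is a $(P\oplus K)$-computable property of $\pi$ and $N$, so by $\BS_1(P\oplus K)$ one $N$ works for all $\pi$. Choose $n\in I$ with $b_n\geq N$, and an $x\geq N$ covered by $\sigma_n$. There is a $\pi$ with $x\in Z(\pi,n)$. Then $x\in Z(\pi,n')$ for all $n'\leq n$, contradicting the choice of $N$.

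Fix such a $\pi$, and an $i<2$ such that $\pi(n)=i$ for cofinally many $n\in I$. Let $R=P\oplus K$ and
\[
\Fcal=\{z_{n,i}:n\in I\text{ and }\pi(n)=i\}.
\]
This set is $\Sigma_1(R)$, with $\pi$ as a number parameter. By $\BS_1(R)$, any finite subset of $\Fcal$ arises from steps below some element of $I$. This gives hypothesis (a) of Proposition~\ref{P:control}. Hypothesis (b) holds because $K(b_n)$ is a $b_n$-pair.

We obtain an infinite $G\subseteq A_i$ such that $G$ and $(Y\oplus G)'$ are $R$-computable. Hence $\BS_2(Y\oplus G)$ holds. Every partial $(Y\oplus G)'$-computable function is partial $R$-computable, and so has a $P$-computable bound. Since $(Y\oplus G)'$ computes $P$, it is tame.
\end{proof}

\section{Building the extension}\label{S:extension}

It remains to iterate the two one-step theorems.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\Mcal=(M,S)$ be topped by $X$, and define $J$ and $\vec R$ from $X$ as in Section~\ref{S:prelim}. Call a set $Y$ that computes $X$ \emph{good} if the appropriate one of the following holds.
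\begin{itemize}
\item If $\IS_2(X)$ holds, we require that $\IS_2(Y)$ hold and that $Y'$ compute no DNC function.
\item If $\IS_2(X)$ fails, we require that $\BS_2(Y)$ hold and that $Y'$ be tame. Note that $\IS_2(Y)$ then fails as well.
\end{itemize}
By Lemmas~\ref{L:coh} and~\ref{L:tame}, the set $X$ is good, and no good set computes an infinite set cohesive for $\vec R$.

Let $Y$ be good. Given an infinite $Y$-computable binary tree, Lemma~\ref{L:lowbasis} provides a path $G$ such that the $\Sigma_2(Y\oplus G)$ and $\Sigma_2(Y)$ relations coincide. Then $Y\oplus G$ is good.

Given a $Y$-computable stable coloring $f$, let $A_i=\{x:\lim_yf(x,y)=i\}$. This partition is $Y'$-computable. By Theorem~\ref{T:ind} or Theorem~\ref{T:noind}, there are an $i<2$ and an infinite $G\subseteq A_i$ such that $Y\oplus G$ is good. Define $h_0=\min G$, and let $h_{n+1}$ be the least $y>h_n$ in $G$ such that $f(h_l,y)=i$ for all $l\leq n$. Such a $y$ exists by $\BS_2(Y\oplus G)$, and the recursion is total by $\IS_1(Y\oplus G)$. So $Y\oplus G$ computes an infinite homogeneous set for $f$.

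Each set computes only countably many trees and colorings. By dovetailing, we obtain an $\omega$-sequence of good sets $X=Y_0,Y_1,\ldots$, each computable in the next, such that every infinite binary tree and every stable coloring computable in some $Y_s$ has a solution computable in a later one. Let $S'$ consist of the sets computable in some $Y_s$. Then $(M,S')$ is an $\omega$-extension of $\Mcal$ that satisfies $\WKL_0+\SRT^2_2$. It satisfies $\IS^0_2$ if $\Mcal$ does. It contains $\vec R$ but no infinite set cohesive for $\vec R$, so it does not satisfy $\COH$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
For (1), suppose that a $\Sigma^1_1$ sentence is consistent with $\RCA_0+\BS^0_2$, or with $\RCA_0+\IS^0_2$. Take a countable model of it, and keep only the sets computable in a witness to the sentence. This is a topped model of the same theory. Theorem~\ref{T:main} extends it without changing the truth of arithmetical formulas, so the sentence holds in the extension.

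For (2), necessity holds because $\SRT^2_2$ implies $\BS^0_2$. For sufficiency, apply the theorem to $M$ together with its computable sets.

For (3), every finite part of $\Gamma$ is consistent with $\RCA_0+\BS^0_2$. By (1) and compactness, $\Gamma$ is consistent with $\WKL_0+\SRT^2_2+\neg\COH$. Finally, $\RT^2_2$ implies $\COH$.
\end{proof}

\section{Questions and further directions}\label{S:questions}

Our first question concerns the number of colors. Let $\SRT^2_{<\infty}$ be stable Ramsey's theorem for pairs with any finite number of colors. It implies $\BS^0_3$~\cite{CJS}, and is $\Pi^1_1$-conservative over $\RCA_0+\BS^0_3$ by Slaman and Yokoyama~\cite{SY}. Over the standard model it adds nothing to $\SRT^2_2$. Over a nonstandard one, the proof of Proposition~\ref{P:liu} would have to cope with nonstandardly many branches, and to preserve one more level of bounding.

\begin{question}
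Is $\RCA_0+\SRT^2_{<\infty}+\neg\COH$ a $\Pi^1_1$-conservative extension of $\RCA_0+\BS^0_3$?
\end{question}

We have avoided PA degrees at the level of jumps. Liu's separation of $\RT^2_2$ from $\WKL_0$ avoids them at the level of the sets themselves. Our reflecting sets are columns of a coded Scott set, and we have made no attempt to keep the solutions from computing them.

\begin{question}
Does every countable topped model of $\RCA_0+\BS^0_2$ have an $\omega$-extension satisfying $\RCA_0+\RT^2_2$ but not $\WKL_0$?
\end{question}

Finally, countability was used in Proposition~\ref{P:liu}, in Lemma~\ref{L:SS}, and in the final iteration. It would be interesting to know whether it is needed.

\begin{question}
Is there an uncountable first-order structure $M$ that can be expanded to a model of $\RCA_0+\SRT^2_2$, but all of whose expansions of this kind satisfy $\COH$?
\end{question}

\begin{thebibliography}{99}

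\bibitem{Belanger}
David~R. Belanger.
\newblock Conservation theorems for the cohesiveness principle.
\newblock arXiv:2212.13011.

\bibitem{CDHP}
Peter~A. Cholak, Damir~D. Dzhafarov, Denis~R. Hirschfeldt, and Ludovic Patey.
\newblock Some results concerning the $\mathsf{SRT}^2_2$ vs.\ $\mathsf{COH}$ problem.
\newblock {\em Computability}, 9:193--217, 2020.
\newblock arXiv:1901.10326.

\bibitem{CJS}
Peter~A. Cholak, Carl~G. Jockusch, and Theodore~A. Slaman.
\newblock On the strength of {R}amsey's theorem for pairs.
\newblock {\em J. Symbolic Logic}, 66(1):1--55, 2001.

\bibitem{CSY2}
C.~T. Chong, Theodore~A. Slaman, and Yue Yang.
\newblock $\Pi^1_1$-conservation of combinatorial principles weaker than {R}amsey's theorem for pairs.
\newblock {\em Adv. Math.}, 230(3):1060--1077, 2012.

\bibitem{CSY}
C.~T. Chong, Theodore~A. Slaman, and Yue Yang.
\newblock The metamathematics of stable {R}amsey's theorem for pairs.
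\newblock {\em J. Amer. Math. Soc.}, 27(3):863--892, 2014.

\bibitem{Flood}
Stephen Flood.
\newblock Reverse mathematics and a {R}amsey-type {K\"o}nig's lemma.
\newblock {\em J. Symbolic Logic}, 77(4):1272--1280, 2012.

\bibitem{Hajek}
Petr H\'ajek.
\newblock Interpretability and fragments of arithmetic.
\newblock In {\em Arithmetic, Proof Theory, and Computational Complexity}, pages 185--196. Oxford University Press, 1993.

\bibitem{HP}
Petr H\'ajek and Pavel Pudl\'ak.
\newblock {\em Metamathematics of First-Order Arithmetic}.
\newblock Springer, Berlin, 1993.

\bibitem{Hirschfeldt}
Denis~R. Hirschfeldt.
\newblock {\em Slicing the Truth}.
\newblock World Scientific, Hackensack, NJ, 2014.

\bibitem{Hwang}
Hwang.
\newblock Proof of the $\Pi^1_1$-conservativity of $\mathsf{RT}^2_2$ over $\mathsf{RCA}_0+\mathsf{B}\Sigma^0_2$, 2026.
\newblock As reported in Section~1.1 of~\cite{Patey}.

\bibitem{JS}
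Carl Jockusch and Frank Stephan.
\newblock A cohesive set which is not high.
\newblock {\em Math. Logic Quart.}, 39(4):515--530, 1993.

\bibitem{KM}
Mushfeq Khan and Joseph~S. Miller.
\newblock Forcing with bushy trees.
\newblock {\em Bull. Symb. Log.}, 23(2):160--180, 2017.

\bibitem{KY}
Alexander~P. Kreuzer and Keita Yokoyama.
\newblock On principles between $\Sigma_1$- and $\Sigma_2$-induction, and monotone enumerations.
\newblock {\em J. Math. Log.}, 16(1):1650004, 2016.

\bibitem{LPY}
Quentin Le~Hou\'erou, Ludovic Levy~Patey, and Keita Yokoyama.
\newblock Conservation of {R}amsey's theorem for pairs and well-foundedness.
\newblock arXiv:2402.11616.

\bibitem{Liu}
Jiayi Liu.
\newblock $\mathsf{RT}^2_2$ does not imply $\mathsf{WKL}_0$.
\newblock {\em J. Symbolic Logic}, 77(2):609--620, 2012.

\bibitem{Mileti}
Joseph~R. Mileti.
\newblock {\em Partition Theorems and Computability Theory}.
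\newblock PhD thesis, University of Illinois at Urbana-Champaign, 2004.

\bibitem{MP}
Benoit Monin and Ludovic Patey.
\newblock $\mathsf{SRT}^2_2$ does not imply $\mathsf{RT}^2_2$ in $\omega$-models.
\newblock {\em Adv. Math.}, 389:107903, 2021.

\bibitem{Patey}
Ludovic Patey.
\newblock The first-order part of the {O}rdered {V}ariable {W}ord theorem.
\newblock arXiv:2610.27643, 2026.

\bibitem{PY}
Ludovic Patey and Keita Yokoyama.
\newblock The proof-theoretic strength of {R}amsey's theorem for pairs and two colors.
\newblock {\em Adv. Math.}, 330:1034--1070, 2018.

\bibitem{Simpson}
Stephen~G. Simpson.
\newblock {\em Subsystems of Second Order Arithmetic}.
\newblock Cambridge University Press, second edition, 2009.

\bibitem{SS}
Stephen~G. Simpson and Rick~L. Smith.
\newblock Factorization of polynomials and $\Sigma^0_1$ induction.
\newblock {\em Ann. Pure Appl. Logic}, 31:289--306, 1986.

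\bibitem{SY}
Theodore~A. Slaman and Keita Yokoyama.
\newblock The strength of {R}amsey's theorem for pairs and arbitrarily many colors.
\newblock {\em J. Symbolic Logic}, 83(4):1610--1617, 2018.

\bibitem{Yokoyama}
Keita Yokoyama.
\newblock On $\Pi^1_1$ conservativity for $\Pi^1_2$ theories in second order arithmetic.
\newblock In {\em Proceedings of the 10th Asian Logic Conference}, pages 375--386. World Scientific, 2010.

\end{thebibliography}

\end{document}
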